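\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Dis}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\newenvironment{pf}[1][Proof]{\noindent{\bf #1. }}{\hfill$\blacksquare$\bigskip}

\begin{document}

\begin{center}
{\Large\sc Global strong solutions of the three-dimensional Navier--Stokes--Fourier system down to the energy-critical growth of the viscosity}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

\begin{abstract}
We study an incompressible Newtonian fluid on the three-dimensional torus, heated by its own friction, whose viscosity and heat conductivity are proportional to a power $\theta^\alpha$ of the temperature. For $1/6\leq\alpha<1/2$ and any Prandtl number, we construct global strong solutions from arbitrary data of finite energy with temperature bounded away from zero. The value $\alpha=1/6$ is the one at which the total energy is scale invariant. The proof combines a temperature-weighted enstrophy with the Fisher information of the temperature. In this functional, the entropy production acts as a damping which absorbs the vortex stretching. We also show that the resulting estimate is false for every $0<\alpha<1/6$.
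\end{abstract}

\medskip
\noindent{\bf Key words.} Navier--Stokes--Fourier system. Strong solutions. Critical scaling. Fisher information.

\medskip
\noindent{\bf AMS Subject classification.} 35Q35, 35D35, 76D03.

\section{Introduction}

The subject of this paper is the effect of viscous heating on the growth of the enstrophy in three-dimensional flows. A flow which concentrates dissipates kinetic energy, and the heat appears where the gradients are largest. If the viscosity increases with the temperature, the fluid therefore becomes more viscous where a singularity would form. The question is how fast the viscosity must grow for this feedback to control the vortex stretching for large data.

On the torus $\T=\R^3/\mathbb Z^3$, the velocity $v$, the pressure $p$ and the temperature $\theta$ solve
\begin{equation}\label{nsf}
\left\{\begin{array}{l}
\dt v+v\cdot\nabla v+\nabla p=\dv(2\mu\theta^\alpha D),\qquad \dv v=0,\\[0.25cm]
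\dt\theta+v\cdot\nabla\theta=\kappa\dv(\theta^\alpha\nabla\theta)+2\mu\theta^\alpha|D|^2,
\end{array}\right.
\end{equation}
where $D=\frac12(\nabla v+\nabla v^T)$. The constants $\mu,\kappa>0$ are arbitrary, and so is the Prandtl number $\mu/\kappa$. On the initial values we assume only that
\begin{equation}\label{data}
\dv v_0=0,\qquad \theta_0\geq\theta_*,\qquad
E:=\int_{\T}\Big(\frac12|v_0|^2+\theta_0\Big)\,dx<\infty,
\end{equation}
for some constant $\theta_*>0$.

Let $\X(s,T)$ be the set of pairs $(v,\theta)$ with $\dv v=0$, $\theta\geq\theta_*$ and
$$
v,\ \sqrt\theta\ \in\ L^\infty(s,T;H^1(\T))\cap L^2(s,T;H^2(\T)).
$$
A \emph{global strong solution} is a distributional solution of (\ref{nsf}) which belongs to $\X(s,T)$ for all $0<s<T$, and for which $(v,\sqrt\theta)$ is continuous from $[0,\infty)$ to $L^2$, with value $(v_0,\sqrt{\theta_0})$ at $t=0$. For $\delta\geq0$ we set
\begin{equation}\label{Fdelta}
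F_\delta(t)=\int_{\T}\theta^{-\delta}\Big(\frac12|\omega|^2+\frac\alpha4\frac{|\nabla\theta|^2}{\theta}\Big)\,dx,
\qquad \omega=\curl v.
\end{equation}

Our main result reads as follows.

\begin{theo}\label{main}
Let $1/6\leq\alpha<1/2$ and $\mu,\kappa>0$. For any initial values satisfying (\ref{data}), the system (\ref{nsf}) has a global strong solution. It solves both equations almost everywhere, conserves the total energy, and satisfies, for every $t>0$,
\begin{equation}\label{smoothing}
\begin{aligned}
\|\nabla v(t)\|_{L^2}^2+\|\nabla\sqrt\theta(t)\|_{L^2}^2&\leq C\,(t^{-1}+t^{-2}),\\
\int_t^\infty\big(\|\nabla^2v\|_{L^2}^2+\|\nabla^2\sqrt\theta\|_{L^2}^2\big)\,d\tau&\leq C\,t^{-1}.
\end{aligned}
\end{equation}
If the initial values are smooth, the solution belongs to $\X(0,T)$ for all $T$, and
\begin{equation}\label{linear}
F_\delta(t)\leq C\,F_\delta(0)\qquad\text{for all }t>0.
\end{equation}
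Here $\delta\in(0,\alpha)$ depends only on $\alpha,\mu,\kappa$, and $C$ depends only on $\alpha,\mu,\kappa,\theta_*$ and an upper bound for $E$.
\end{theo}

The exponent $1/6$ is dictated by scaling. On $\R^3$, the system is invariant under
$$
v_\lambda=\lambda^{\gamma}v(\lambda^{1+\gamma}t,\lambda x),\qquad
\theta_\lambda=\lambda^{2\gamma}\theta(\lambda^{1+\gamma}t,\lambda x),\qquad
\gamma=\frac1{1-2\alpha},
$$
and the energy is multiplied by $\lambda^{2\gamma-3}$. The problem is thus energy critical for $\alpha=1/6$. It is supercritical for smaller exponents, which include the classical Navier--Stokes equations $\alpha=0$.

There is a parallel with Ladyzhenskaya's fluids, whose viscosity grows like $|D|^{r-2}$. They have global periodic strong solutions for $r\geq 11/5$, see \cite{MNRR}. Heuristically, friction raises $\theta^{1-\alpha}$ by an amount of order $|D|$ during one turnover time. This corresponds to $r-2=\alpha/(1-\alpha)$, which sends $\alpha=1/6$ to $r=11/5$. In (\ref{nsf}), however, there is no pointwise relation between viscosity and strain. The heating takes time, and meanwhile the heat is transported and conducted away.

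\medskip
Large-data weak solutions for heat-conducting incompressible fluids were constructed by Lions \cite[Section 3.4]{Lions} and, for temperature-dependent coefficients, by Feireisl and M\'alek \cite{FM} and Bul\'\i\v cek, Feireisl and M\'alek \cite{BFM}. In these theories the temperature equation holds only as an inequality. The entropy equality is known for power-law fluids with $r\geq11/5$ \cite{ABK}. As for higher regularity, Bul\'\i\v cek, Kaplick\'y and M\'alek \cite{BKM} proved $L^2$-maximal regularity for a class of viscosities when the convective terms are dropped. Mucha and \'Swierczewska-Gwiazda \cite{MS} treated increasing viscosities when the initial temperature is sufficiently high.

The closest work is that of Tarfulea \cite{Tar}, to whom the idea of weighing the enstrophy against the temperature is due. For a model in which viscosity and conductivity grow with the temperature, he obtains an a priori bound for large data. In the incompressible case it requires that the conductivity be proportionately larger than the viscosity, and that the unknown temperature remain bounded as a Muckenhoupt weight. Theorem \ref{main} needs no assumption of either kind. We know of no unconditional result in the literature giving strong solutions of (\ref{nsf}) for arbitrary data, for any $\alpha$.

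\medskip
The proof rests on three observations. First, the viscosity gradient contributes to the enstrophy balance a term without sign, and this term is cancelled exactly by the effect of the heating on the Fisher information $\int|\nabla\theta|^2/\theta$. This fixes the factor $\alpha/4$ in (\ref{Fdelta}). The use of the Fisher information of the temperature to cancel a coupling term was introduced in thermoelasticity by Bies and Cie\'slak \cite{BC}, see also \cite{BCF}.

Second, when it is written with the vorticity, this cancellation is local. It therefore survives the insertion of the weight $\theta^{-\delta}$ for small $\delta$, and no weighted estimate of the pressure is needed. The weight produces a damping at a rate proportional to the entropy production. Third, one H\"older inequality bounds the stretching terms by this damping, the diffusion and the rate of energy dissipation. The powers of $\theta$ in it balance precisely at $\alpha=1/6$.

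Below this value the estimate breaks down.

\begin{theo}\label{sharp}
Let $0<\alpha<1/6$, $\mu,\kappa>0$, $0\leq\delta\leq1/2$ and $K\geq1$. There exist smooth initial values with $\theta_0\geq1$ and $E\leq2$ for which no global strong solution satisfies $F_\delta(t)\leq KF_\delta(0)$ for all $t>0$.
\end{theo}

Within the range $0<\alpha<1/2$, the conclusion of Theorem \ref{main} thus holds if and only if $\alpha\geq1/6$. Theorem \ref{sharp} does not assert that solutions blow up. We also stress that, although the velocity in Theorem \ref{main} lies in the Prodi--Serrin class for positive times, we prove neither uniqueness nor smoothness beyond the class $\X$. The hard-sphere exponent $\alpha=1/2$ is a limit case which we do not cover.

\medskip
Section \ref{sec:balance} collects the basic balance laws. The weighted inequality is proved in Section \ref{sec:weighted}. In Section \ref{sec:approx} we solve a system with truncated convection, and in Section \ref{sec:critical} we remove the truncation and prove Theorem \ref{main}. Theorem \ref{sharp} is proved in the appendix.

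\section{Energy and entropy balance}\label{sec:balance}

In Sections \ref{sec:balance} to \ref{sec:approx} we only assume $0<\alpha<1/2$. Integrals without a domain are over $\T$, repeated indices are summed, and $\|\cdot\|_q$ is the norm of $L^q(\T)$. We write
$$
y=\sqrt\theta,\qquad \ell=\frac{\nabla\theta}{\theta},\qquad
\xi=\frac{\nabla\theta}{\sqrt\theta}=2\nabla y,\qquad
U=\Big(\omega,\sqrt{\tfrac\alpha2}\,\xi\Big),\qquad H=2\mu\theta^\alpha|D|^2.
$$
Then $F_\delta=\frac12\int\theta^{-\delta}|U|^2$, the field $U$ has mean zero, and $\|\nabla v\|_2^2=\|\omega\|_2^2=2\|D\|_2^2$. It is convenient to allow a measurable factor $\chi=\chi(t)\in[0,1]$ in the convective terms:
\begin{equation}\label{nsfchi}
\left\{\begin{array}{l}
\dt v+\chi\, v\cdot\nabla v+\nabla p=\dv(2\mu\theta^\alpha D),\qquad \dv v=0,\\[0.25cm]
\dt\theta+\chi\, v\cdot\nabla\theta=\kappa\dv(\theta^\alpha\nabla\theta)+H.
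\end{array}\right.
\end{equation}

\begin{prop}\label{balance}
Let $(v,\theta)\in\X(s,T)$ solve (\ref{nsfchi}) in the sense of distributions. Then $\dt v$, $\nabla p$ and $\dt y$ are bounded in $L^{5/3}((s,T)\times\T)$ in terms of the norms defining $\X(s,T)$. The equations hold almost everywhere, and so does
\begin{equation}\label{eqy}
\dt y+\chi\, v\cdot\nabla y=\kappa\dv(\theta^\alpha\nabla y)+\theta^{\alpha-1/2}\big(\kappa|\nabla y|^2+\mu|D|^2\big).
\end{equation}
Moreover,
\begin{equation}\label{energy}
\frac{d}{dt}\int\theta=-\frac{d}{dt}\int\frac{|v|^2}2=\int H,\qquad
\frac{d}{dt}\int\frac{\theta^{1-\alpha}}{1-\alpha}=\int\big(\mu|\omega|^2+\kappa\alpha|\xi|^2\big).
\end{equation}
\end{prop}

\begin{pf}
By Sobolev's inequality and interpolation, we have in space-time
\begin{equation}\label{embed}
v,\,y\in L^{10},\qquad \nabla v,\,\nabla y\in L^{10/3}.
\end{equation}
The function $\theta^{\alpha-1/2}$ is bounded, so $\theta^\alpha\leq Cy$ and $|\nabla\theta^\alpha|\leq C|\nabla y|$. Hence $v\cdot\nabla v$ and $\dv(\theta^\alpha D)$ are in $L^{5/3}$. So are $\dt v$ and $\nabla p$, by the boundedness of the Leray projection. In the same way, all terms of the temperature equation are in $L^{10/7}$. The chain rule then gives (\ref{eqy}), whose terms are in $L^{5/3}$. To get (\ref{energy}), multiply the first equation by $v$, and the second one by $1$ and by $\theta^{-\alpha}$.
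\end{pf}

In particular, a global strong solution of (\ref{nsfchi}) conserves the total energy. Since $\int\theta^{1-\alpha}\leq E^{1-\alpha}$, it also satisfies
\begin{equation}\label{integrated}
\int_0^\infty\!\!\int H\leq E,\qquad \int_0^\infty F_0\,dt\leq C(\alpha,\mu,\kappa)\,E^{1-\alpha}.
\end{equation}

We shall pass to the limit twice, each time with the next lemma.

\begin{lemm}\label{compact}
Let $(v_n,\theta_n)$ be bounded in $\X(s,T)$, with $\dt(v_n,y_n)$ bounded in $L^{5/3}(s,T;H^{-1})$. Along a subsequence, $(v_n,y_n)$ converges in $C([s,T];L^2)\cap L^2(s,T;H^1)$, and the limit defines an element of $\X(s,T)$. The quantities $v_n\otimes v_n$, $v_n\theta_n$, $\theta_n^\alpha D_n$, $\theta_n^\alpha\nabla\theta_n$ and $H_n$ converge in $L^1$ to those of the limit.
\end{lemm}

\begin{pf}
The first assertion is the Aubin--Lions--Simon lemma \cite{Simon}. By (\ref{embed}), the functions $v_n,y_n$ then converge in $L^q$ for $q<10$, and their gradients converge in $L^q$ for $q<10/3$. H\"older's inequality gives the second assertion.
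\end{pf}

\section{Weighted dissipation principle}\label{sec:weighted}

We introduce
$$
Q=|\ell|^2+\frac{|D|^2}{\theta},\qquad G=|\nabla^2v|^2+|\nabla\xi|^2+Q\,|\xi|^2.
$$
Up to constant factors, $\theta^\alpha Q$ is the entropy production $\kappa\theta^\alpha|\ell|^2+H/\theta$. Note that
$$
Q|\xi|^2=|\ell|^2|\xi|^2+|\ell|^2|D|^2.
$$
Given $\delta$, we always write $m=\alpha-\delta$. The goal of this section is the following inequality.

\begin{prop}\label{weighted}
There exist $\delta_0\in(0,\alpha)$ and $c_0>0$, depending only on $\alpha,\mu,\kappa$, with the following property. Let $(v,\theta)\in\X(0,T)$ solve (\ref{nsfchi}), with $\theta^\alpha G\in L^1((0,T)\times\T)$, and let $0<\delta\leq\delta_0$. Then $F_\delta$ coincides almost everywhere with an absolutely continuous function, and
\begin{equation}\label{mainineq}
\frac{dF_\delta}{dt}+c_0\int\theta^m\big(G+\delta\,Q|\omega|^2\big)\leq\chi\int\theta^{-\delta}|D|\,|U|^2.
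\end{equation}
\end{prop}

Since the solution is not known to be smooth, we begin with a chain rule.

\begin{lemm}\label{chain}
Let $(v,\theta)\in\X(0,T)$ solve (\ref{nsfchi}), and let $0<\delta<\alpha$. Let $W\in L^\infty(0,T;L^2)$ be a vector field such that
$$
\dt W+\chi\,v\cdot\nabla W=\partial_j\Phi_j+S
$$
in the sense of distributions, where $\theta^\alpha|\nabla W|^2$, $\theta^{-\alpha}|\Phi|^2$, $|S|$ and $|S||W|$ are integrable on $(0,T)\times\T$. Then $\theta^mQ|W|^2$ is integrable, and in $\mathcal D'(0,T)$
\begin{equation}\label{chainid}
\begin{aligned}
\frac{d}{dt}\int\theta^{-\delta}\frac{|W|^2}2={}&\int\theta^{-\delta}\big(S\cdot W-\Phi_j\cdot\partial_jW\big)
-\delta\int\theta^m\Big(\mu\frac{|D|^2}\theta+\kappa\frac{1+\delta}2|\ell|^2\Big)|W|^2\\
&+\delta\int\theta^{-\delta}\ell_j\big(\Phi_j+\kappa\theta^\alpha\partial_jW\big)\cdot W.
\end{aligned}
\end{equation}
\end{lemm}

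\begin{pf}
{\it Step 1.} The pair $Z=(\theta,W)$ solves $\dt Z=\partial_j\tilde\Phi_j+\tilde S$, with
$$
\tilde\Phi_j=(\kappa\theta^\alpha\partial_j\theta,\Phi_j),\qquad \tilde S=(H,S)-\chi\,v\cdot\nabla Z.
$$
By (\ref{embed}), the function $\theta^\alpha|\nabla\theta|^2\leq Cy^3|\nabla y|^2$ is integrable. Hence $\nabla Z\in L^2$, $\theta^{-\alpha}|\tilde\Phi|^2\in L^1$ and $\tilde S\in L^1$. Let $b(\theta,W)$ be a $C^2$ function, bounded together with its first two derivatives, which vanishes for $\theta\geq K$. We claim that
\begin{equation}\label{renorm}
\frac{d}{dt}\int b(Z)=\int b'(Z)\cdot(H,S)-\int\tilde\Phi_j\cdot b''(Z)\,\partial_jZ.
\end{equation}
Denote by a superscript $\eps$ the convolution in $x$ with a nonnegative mollifier. The classical chain rule gives
$$
\frac{d}{dt}\int b(Z^\eps)=\int b'(Z^\eps)\cdot\tilde S^\eps-\int\tilde\Phi_j^\eps\cdot b''(Z^\eps)\,\partial_jZ^\eps.
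$$
Only the last term needs care as $\eps\to0$. Its integrand vanishes unless $\theta^\eps\leq K$. On that set, the inequalities of Cauchy--Schwarz and Jensen give
$$
|\tilde\Phi^\eps|^2\leq(\theta^\alpha)^\eps\,\big(\theta^{-\alpha}|\tilde\Phi|^2\big)^\eps
\leq K^\alpha\big(\theta^{-\alpha}|\tilde\Phi|^2\big)^\eps.
$$
The integrand is therefore dominated by a constant times $|\nabla Z^\eps|^2+(\theta^{-\alpha}|\tilde\Phi|^2)^\eps$, which converges in $L^1$. So we can pass to the limit. The transport term disappears because $\int v\cdot\nabla b(Z)=0$, and (\ref{renorm}) follows.

\smallskip
\noindent{\it Step 2.} Take $b=\theta^{-\delta}\psi(\theta/K)h(W)$, where $\psi$ is smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and
$$
h(W)=\frac{|W|^2}{2(1+|W|^2/L)}.
$$
For fixed $L$, the integrands in (\ref{renorm}) are bounded, uniformly in $K$, by a constant times the integrable function $|S|+\theta^\alpha Q+\theta^\alpha|\nabla W|^2+\theta^{-\alpha}|\Phi|^2$. Letting $K\to\infty$, we find
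\begin{align*}
\frac{d}{dt}\int\theta^{-\delta}h={}&\int\theta^{-\delta}\big(S\cdot h'-\Phi_j\cdot h''\partial_jW\big)
-\delta\int\theta^m\Big(2\mu\frac{|D|^2}\theta+\kappa(1+\delta)|\ell|^2\Big)h\\
&+\delta\int\theta^{-\delta}\ell_j\big(\Phi_j+\kappa\theta^\alpha\partial_jW\big)\cdot h'.
\end{align*}
We have $|h'|^2\leq2h\leq|W|^2$ and $|h''|\leq C$, uniformly in $L$. The last integrand is thus at most
$$
\frac\kappa2\theta^m|\ell|^2h+C\theta^{-\delta}\big(\theta^{-\alpha}|\Phi|^2+\theta^\alpha|\nabla W|^2\big).
$$
Integrating in time, we bound $\int_0^T\!\int\theta^mQh$ independently of $L$. By monotone convergence, $\theta^mQ|W|^2$ is integrable. Dominated convergence as $L\to\infty$ then gives (\ref{chainid}).
\end{pf}

The next two lemmas concern a fixed time at which $v,y\in H^2$. At such a time $\theta$ is bounded above and below, and $\nabla v,\nabla y\in L^6$. The integrations by parts are therefore justified by density.

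\begin{lemm}\label{korn}
We have $|\nabla^2v|\leq3|\nabla D|$ almost everywhere, and
$$
2\int\theta^m\big(|\dv D|^2+m\,D\ell\cdot\dv D\big)=\int\theta^m\Big(|\nabla D|^2+\frac m2\,\ell\cdot\nabla|D|^2\Big).
$$
\end{lemm}

\begin{pf}
The inequality follows from $\partial_j\partial_kv_i=\partial_jD_{ik}+\partial_kD_{ij}-\partial_iD_{jk}$. Since $\dv v=0$, we have $\Delta v=2\dv D$, and so
$$
\Delta D_{ij}=\partial_i(\dv D)_j+\partial_j(\dv D)_i .
$$
It remains to test this relation with $\theta^mD_{ij}\in H^1$.
\end{pf}

The heat conduction is handled by integrations by parts of the kind systematized by J\"ungel and Matthes \cite{JM}.

\begin{lemm}\label{coercive}
For $0\leq m<1/2$,
$$
\int\theta^m\Big(\dv\xi+\big(m+\tfrac12\big)\ell\cdot\xi\Big)\dv\xi\ \geq\
\int\theta^m\Big(\frac13|\nabla\xi|^2+\frac{1-2m}{40}|\ell|^2|\xi|^2\Big).
$$
\end{lemm}

\begin{pf}
Let $k=2m\in[0,1)$, let $X=\nabla^2y-\frac13(\Delta y)\,\mathrm{Id}$, and set
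\begin{gather*}
A=\int y^k(\Delta y)^2,\qquad A_0=\int y^k|X|^2,\qquad L=\int y^{k-2}|\nabla y|^4,\\
B=\int y^{k-1}|\nabla y|^2\Delta y,\qquad M=\int y^{k-1}\nabla y\cdot X\nabla y.
\end{gather*}
After division by $4$, the claim is that
$$
A+(1+k)B\geq\frac13\Big(A_0+\frac A3\Big)+\frac{1-k}{10}L.
$$
We integrate the divergences of $y^{k-1}|\nabla y|^2\nabla y$ and of $y^k(\Delta y\,\nabla y-\nabla^2y\,\nabla y)$, and obtain
$$
\frac53B+2M=(1-k)L,\qquad A_0-\frac23A=k\Big(\frac23B-M\Big).
$$
These relations can be rewritten as
$$
B=\frac35(1-k)L-\frac65M,\qquad 2kB=\frac43A_0-\frac89A+\frac23k(1-k)L.
$$
Splitting $(1+k)B=2kB+(1-k)B$, we get
$$
A+(1+k)B=\frac A9+\frac43A_0+(1-k)\Big[\Big(\frac35+\frac k{15}\Big)L-\frac65M\Big].
$$
The matrix $X$ is symmetric and trace free, so its eigenvalues are at most $\sqrt{2/3}\,|X|$ in modulus. Since $\frac65\sqrt{2/3}<1$, this gives $\frac65|M|\leq\frac12(A_0+L)$. Therefore
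$$
A+(1+k)B\geq\frac A9+\frac56A_0+\frac{1-k}{10}L,
$$
which implies the claim.
\end{pf}

\begin{pf}[Proof of Proposition \ref{weighted}]
In this proof, $c$ and $C$ depend only on $\alpha,\mu,\kappa$. We take the curl of the momentum equation and the gradient of (\ref{eqy}):
\begin{align*}
\dt\omega+\chi\,v\cdot\nabla\omega&=\curl f+\chi D\omega,
& f&=2\mu\theta^\alpha(\dv D+\alpha D\ell),\\
\dt\xi+\chi\,v\cdot\nabla\xi&=\nabla a+\nabla(H/y)-\chi\,\xi_j\nabla v_j,
& a&=\kappa\theta^\alpha\big(\dv\xi+(\alpha+\tfrac12)\ell\cdot\xi\big).
\end{align*}
Here
$$
\nabla(H/y)=\mu\theta^{\alpha-1/2}\big(2\nabla|D|^2-(1-2\alpha)|D|^2\ell\big).
$$
We apply Lemma \ref{chain} to $W=\omega$ with $\Phi_j=e_j\times f$, and to $W=\xi$ with $\Phi_j=a\,e_j$. The remaining terms form $S$. In both cases
$$
|\Phi|+\theta^\alpha|\nabla W|\leq C\theta^\alpha G^{1/2}.
$$
The conditions on $S$ follow from (\ref{embed}) and from $|\nabla(H/y)||\xi|\leq C\theta^\alpha G$. Young's inequality, applied to the last term of (\ref{chainid}), gives for both choices of $W$
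\begin{equation}\label{both}
\frac{d}{dt}\int\theta^{-\delta}\frac{|W|^2}2+c\,\delta\int\theta^mQ|W|^2\leq I(W)+C\delta\int\theta^mG,
\end{equation}
where $I(W)=\int\theta^{-\delta}(S\cdot W-\Phi_j\cdot\partial_jW)$.

For the vorticity, $-\Phi_j\cdot\partial_j\omega=f\cdot\curl\omega=-2f\cdot\dv D$. Using Lemma \ref{korn} and $\alpha-m=\delta$, we find
\begin{align*}
I(\omega)&=\chi\int\theta^{-\delta}\omega\cdot D\omega-4\mu\int\theta^m\big(|\dv D|^2+\alpha D\ell\cdot\dv D\big)\\
&\leq\chi\int\theta^{-\delta}|D||\omega|^2-\mu\int\theta^m\big(2|\nabla D|^2+\alpha\,\ell\cdot\nabla|D|^2\big)+C\delta\int\theta^mG.
\end{align*}
For the temperature gradient, $-\Phi_j\cdot\partial_j\xi=-a\dv\xi$, and Lemma \ref{coercive} gives
\begin{align*}
I(\xi)\leq{}&\chi\int\theta^{-\delta}|D||\xi|^2+\mu\int\theta^m\big(2\,\ell\cdot\nabla|D|^2-(1-2\alpha)|\ell|^2|D|^2\big)\\
&-\kappa\int\theta^m\Big(\frac13|\nabla\xi|^2+\frac{1-2\alpha}{40}|\ell|^2|\xi|^2\Big)+C\delta\int\theta^mG.
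\end{align*}
In the combination $I(\omega)+\frac\alpha2I(\xi)$, the two terms containing $\ell\cdot\nabla|D|^2$ cancel. Since $\alpha<1/2$ and $|\nabla^2v|\leq3|\nabla D|$, the remaining negative terms control all of $G$:
\begin{equation}\label{cancel}
I(\omega)+\frac\alpha2I(\xi)\leq\chi\int\theta^{-\delta}|D||U|^2-(c-C\delta)\int\theta^mG.
\end{equation}
We insert this in (\ref{both}) and choose $\delta_0$ small.
\end{pf}

Inequality (\ref{cancel}) concerns a fixed time and does not use the evolution equations. It also holds for $\delta=0$.

\section{Approximation arguments}\label{sec:approx}

The weighted test functions used above are not admissible in a Galerkin scheme. We therefore first solve a problem for which the unweighted estimate suffices. We truncate the convection as in the globally modified Navier--Stokes equations of Caraballo, Real and Kloeden \cite{CRK}.

\begin{prop}\label{truncated}
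Let $R>0$, and let the initial values be smooth and satisfy (\ref{data}). The system (\ref{nsfchi}) with
\begin{equation}\label{chiR}
\chi(t)=\frac{R}{\max\{R,\|\nabla v(t)\|_2\}}
\end{equation}
has a global strong solution such that, for every $T$, $(v,\theta)\in\X(0,T)$ and $\theta^\alpha G\in L^1((0,T)\times\T)$. Moreover $F_\delta(t)\to F_\delta(0)$ as $t\to0$, for every $\delta\geq0$.
\end{prop}

\begin{pf}
{\it Step 1.} Let $P_n$ be the orthogonal projection onto divergence-free trigonometric polynomials of degree at most $n$. We look for $v_n=P_nv_n$ solving the projection of the momentum equation, and for $\theta_n$ solving the temperature equation exactly. The factor $\chi_n$ is given by (\ref{chiR}), and the initial values are $(P_nv_0,\theta_0)$.

This is a locally Lipschitz system of ordinary differential equations coupled to one quasilinear parabolic equation. It has a local classical solution, smooth in $x$, by Schauder theory \cite{LSU} and a fixed point argument. This solution satisfies the first identity in (\ref{energy}), so $v_n$ stays bounded in every $C^k(\T)$, with bounds depending on $n$. By the maximum principle,
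$$
\theta_*\leq\theta_n\leq\big(\|\theta_0\|_\infty^{1-\alpha}+C_nt\big)^{1/(1-\alpha)}.
$$
The scalar equation is thus uniformly parabolic on bounded time intervals. The De Giorgi--Nash and Schauder estimates \cite{LSU} then extend the solution to all times.

\smallskip
\noindent{\it Step 2.} We drop the index $n$. The field $-\Delta v=\curl\omega$ is an admissible test function. With the notation of (\ref{both}) for $\delta=0$, it gives $\frac{d}{dt}\frac12\|\omega\|_2^2=I(\omega)$. The temperature equation gives $\frac{d}{dt}\frac12\|\xi\|_2^2=I(\xi)$. By (\ref{cancel}), (\ref{chiR}) and the Gagliardo--Nirenberg inequality,
$$
\frac{dF_0}{dt}+c\int\theta^\alpha G\leq\chi\|D\|_2\|U\|_4^2\leq CR\,\|U\|_2^{1/2}\|\nabla U\|_2^{3/2}
\leq\frac c2\int\theta^\alpha G+C_RF_0,
$$
where $C_R$ does not depend on $n$. Since $P_n$ does not increase the enstrophy,
\begin{equation}\label{galerkin}
F_0(t)+\frac c2\int_0^t\!\!\int\theta^\alpha G\leq e^{C_Rt}F_0(0),
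\end{equation}
with $F_0(0)$ computed from $(v_0,\theta_0)$.

\smallskip
\noindent{\it Step 3.} By (\ref{galerkin}) and the conservation of energy, the sequence is bounded in $\X(0,T)$ for every $T$. The time derivatives are bounded in $L^{5/3}(0,T;H^{-1})$, as in the proof of Proposition \ref{balance}. We apply Lemma \ref{compact} and extract a diagonal subsequence. We may assume that $v_n$, $y_n$, their gradients and $\chi_n$ converge almost everywhere. The limit then solves (\ref{nsfchi}) with (\ref{chiR}).

Inequality (\ref{galerkin}) passes to the limit for every $t$. Indeed, $\theta_n^{\alpha/2}\nabla^2v_n$ and $\theta_n^{\alpha/2}\nabla\xi_n$ converge weakly in $L^2$ to the corresponding limits, and Fatou's lemma applies to $\theta_n^\alpha Q_n|\xi_n|^2$. Finally, $U(t)$ converges weakly to $U(0)$ in $L^2$ as $t\to0$, and (\ref{galerkin}) makes this convergence strong. As $\theta(t)^{-\delta}$ is bounded and converges in measure, $F_\delta(t)\to F_\delta(0)$.
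\end{pf}

\section{Critical interpolation argument}\label{sec:critical}

We now assume $1/6\leq\alpha<1/2$, fix $\delta=\delta_0$, and set
$$
\Dis(t)=\int\theta^m\big(G+Q|\omega|^2\big).
$$
Constants in this section depend only on $\alpha,\mu,\kappa,\theta_*$ and an upper bound for $E$. In particular they do not depend on $R$. Since $m>0$,
\begin{equation}\label{Dcontrols}
\|\nabla^2v\|_2^2+\|\nabla^2y\|_2^2+\int\theta^m\big(|\nabla U|^2+Q|U|^2\big)\leq C\,\Dis.
\end{equation}

The lower bound on $\alpha$ is used only in the following lemma.

\begin{lemm}\label{holder}
At any time at which $v,y\in H^2$ and $\int\theta\leq E$,
$$
\int\theta^{-\delta}|D||U|^2\leq C\,\Dis^{2/3}\Big(F_\delta\int H\Big)^{1/3}.
$$
\end{lemm}

\begin{pf}
By (\ref{Dcontrols}), $\|\nabla(\theta^{m/2}U)\|_2^2\leq C\Dis$. Since $U$ has mean zero, we also have
$$
\|\theta^{m/2}U\|_1^2\leq E^m\|U\|_2^2\leq C\|\nabla U\|_2^2\leq C\Dis.
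$$
Sobolev's inequality thus gives $\|\theta^{m/2}U\|_6^2\leq C\Dis$. Now we use the pointwise identity
$$
\theta^{-\delta}|D||U|^2=\theta^{\frac16-\alpha}
\Big(\theta^{m}\frac{|D|^2}{\theta}|U|^2\Big)^{\frac16}
\big(\theta^{3m}|U|^6\big)^{\frac16}
\big(\theta^\alpha|D|^2\big)^{\frac13}
\big(\theta^{-\delta}|U|^2\big)^{\frac13}.
$$
The first factor is at most $\theta_*^{1/6-\alpha}$. By H\"older's inequality with exponents $6,6,3,3$, the integral is bounded by
$$
C\,\Dis^{1/6}\,\Dis^{1/2}\Big(\int H\Big)^{1/3}F_\delta^{1/3}.
$$
This is the stated bound.
\end{pf}

\begin{corr}\label{uniform}
Let $(v,\theta)$ be given by Proposition \ref{truncated}. For $s=0$ and for almost every $s>0$,
\begin{equation}\label{uni}
\sup_{t>s}F_\delta(t)+\int_s^\infty\Dis\,dt\leq CF_\delta(s),\qquad
\sup_{t>s}F_0(t)\leq C\big(F_0(s)+F_0(s)^2\big).
\end{equation}
\end{corr}

\begin{pf}
Proposition \ref{weighted}, Lemma \ref{holder} and Young's inequality give
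$$
\frac{dF_\delta}{dt}+c\,\Dis\leq C\Big(\int H\Big)F_\delta.
$$
By (\ref{integrated}), the time integral of $\int H$ is at most $E$. Gronwall's lemma yields the first estimate for almost every $s$, with an essential supremum in $t$.

Next we write (\ref{mainineq}) in integrated form for a sequence of exponents tending to $0$, drop the dissipation, and pass to the limit by dominated convergence. We have
$$
\int|D||U|^2\leq\|D\|_2\|U\|_4^2\leq CF_0^{1/2}\|\nabla U\|_2^2\leq CF_0^{1/2}\Dis .
$$
Hence, for almost all $s<t$,
$$
F_0(t)\leq F_0(s)+C\int_s^tF_0^{1/2}\,\Dis\,d\tau.
$$
The essential supremum $M$ of $F_0$ on $(s,T)$ is finite, and it satisfies $M\leq F_0(s)+CM^{1/2}F_\delta(s)$. Since $F_\delta\leq\theta_*^{-\delta}F_0$ and $T$ is arbitrary, the second estimate follows.

The pair $(v,y)$ is continuous in $L^2$ and weakly continuous in $H^1$. Thus $F_0$ and $F_\delta$ are lower semicontinuous in time, and the bounds hold for every $t>s$. The case $s=0$ follows from the last assertion of Proposition \ref{truncated}.
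\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
{\it Step 1: smooth data.} By (\ref{uni}) with $s=0$, the norm $\|\nabla v(t)\|_2$ is bounded independently of $t$ and $R$. We choose $R$ larger than this bound. Then $\chi\equiv1$, and the solution of Proposition \ref{truncated} solves (\ref{nsf}). The first estimate in (\ref{uni}) gives (\ref{linear}).

Let $t>0$. By (\ref{integrated}), there is $s\in(0,t)$ for which (\ref{uni}) holds and $F_0(s)\leq C/t$. Together with (\ref{Dcontrols}), this proves (\ref{smoothing}).

\smallskip
\noindent{\it Step 2: data of finite energy.} We mollify $v_0$ and $\theta_0$. This preserves the lower bound $\theta_*$ and does not increase the energy. The corresponding solutions $(v_n,\theta_n)$ satisfy (\ref{smoothing}) uniformly in $n$. By Proposition \ref{balance} and Lemma \ref{compact}, a subsequence converges on every interval $[s,T]\subset(0,\infty)$. The limit $(v,\theta)$ solves (\ref{nsf}), satisfies (\ref{smoothing}), and for all $t>0$
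\begin{equation}\label{limitenergy}
\tfrac12\|v(t)\|_2^2+\|y(t)\|_2^2=E,\qquad \|v(t)\|_2\leq\|v_0\|_2.
\end{equation}
By Proposition \ref{balance}, the equations hold almost everywhere.

It remains to check that the initial values are attained. By (\ref{integrated}), $(v_n,y_n)$ is bounded in $L^\infty(0,1;L^2)\cap L^2(0,1;H^1)$, hence in $L^{10/3}((0,1)\times\T)$. The fluxes $v_n\otimes v_n$, $\theta_n^\alpha D_n$, $v_ny_n$ and $\theta_n^\alpha\nabla y_n$ are therefore bounded in $L^{5/4}((0,1)\times\T)$. Also, the last term of (\ref{eqy}) is nonnegative. Let $\varphi$ be smooth and divergence free, let $\phi\geq0$ be smooth, and put $y_0=\sqrt{\theta_0}$. In the limit we obtain, for $t\leq1$,
$$
\Big|\int(v(t)-v_0)\cdot\varphi\Big|\leq C_\varphi t^{1/5},\qquad
\int(y(t)-y_0)\,\phi\geq-C_\phi t^{1/5}.
$$
The first inequality and (\ref{limitenergy}) show that $v(t)\to v_0$ in $L^2$ as $t\to0$, and hence that $\|y(t)\|_2\to\|y_0\|_2$. By density, the second inequality gives $\liminf_{t\to0}\int y(t)y_0\geq\|y_0\|_2^2$. So $y(t)\to y_0$ in $L^2$.
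\end{pf}

\appendix
\section{Proof of Theorem \ref{sharp}}

When $\alpha<1/6$, a concentrated flow of bounded energy is almost inviscid, and it can stir a hot spot before the diffusion acts. We use Gavrilov's steady Euler flow \cite{Gav}, see also \cite{CLV}: there exist a nonzero field $V_*\in C_c^\infty(\R^3;\R^3)$ and a smooth function $\Pi$ such that
$$
\dv V_*=0,\qquad V_*\cdot\nabla V_*+\nabla\Pi=0,\qquad V_*\cdot\nabla\Pi=0.
$$

\noindent{\it Step 1: the profiles.} The gradient of $\Pi$ does not vanish identically, since otherwise the trajectories of $V_*$ would be straight lines travelled at constant speed. Choose $\zeta\in C_c^\infty(\R^3)$, nonnegative and positive on the support of $V_*$, such that $V_*\cdot\nabla\zeta\neq0$ at a point where $\nabla\Pi\neq0$. Set $h=\zeta^{2(1-\delta)}$. This function is Lipschitz, and smooth near the support of $V_*$.

Let $\tau=k^{-1/2}\sin(k\Pi)$ and $V=\tau V_*$. Since $\tau$ is a function of $\Pi$, the field $V$ is again a steady Euler flow. If $X_t$ is the flow of $V_*$, then transport by $V$ during a unit time turns $h$ into $h_1(x)=h(X_{-\tau(x)}(x))$. As $k\to\infty$,
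$$
\nabla h_1=-k^{1/2}\cos(k\Pi)\,(V_*\cdot\nabla h)\,\nabla\Pi+O(1),
$$
so $\|\nabla h_1\|_{L^2(\R^3)}\to\infty$. We fix $k$ such that $\|\nabla h_1\|_{L^2}^2\geq4K\|\nabla h\|_{L^2}^2$.

Let $Z$ solve $\dt Z+V\cdot\nabla Z=0$ with $Z(0)=Z_0=L\zeta^2$. The temperature part of $F_\delta$ equals $c_\delta\int|\nabla\theta^{(1-\delta)/2}|^2$, where $c_\delta=\alpha/(1-\delta)^2$. We fix $L$ large enough for the first of the following inequalities; the second one holds by the choice of $k$:
\begin{equation}\label{choice}
\frac12\int_{\operatorname{supp}V}Z_0^{-2\delta}|\curl V|^2\leq J:=c_\delta\|\nabla Z_0^{1-\delta}\|_{L^2}^2,
\qquad c_\delta\|\nabla Z(1)^{1-\delta}\|_{L^2}^2\geq4KJ.
\end{equation}

\noindent{\it Step 2: rescaling.} Fix $\eta>0$ with $\eta^2\int_{\R^3}(\frac12|V|^2+Z_0^2)\leq1$. For large $\lambda$, put $A=\eta\lambda^{3/2}$ and define on the unit cube centered at the origin
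$$
v_0(x)=AV(\lambda x),\qquad \theta_0(x)=1+A^2Z_0(\lambda x)^2.
$$
These data are smooth and periodic, with $\theta_0\geq1$ and $E\leq2$. Suppose that, for all large $\lambda$, they have a global strong solution with $F_\delta(t)\leq KF_\delta(0)$. Write
$$
v(t,x)=A\,\tilde v(A\lambda t,\lambda x),\qquad \theta(t,x)=A^2\,\tilde\theta(A\lambda t,\lambda x).
$$
Then $(\tilde v,\tilde\theta)$ solves (\ref{nsf}) on the torus of side $\lambda$, with $(\mu,\kappa)$ replaced by $(\eps\mu,\eps\kappa)$, where
$$
\eps=A^{2\alpha-1}\lambda=\eta^{2\alpha-1}\lambda^{3\alpha-1/2}\longrightarrow0\qquad\text{as }\lambda\to\infty.
$$
Its energy is at most $2\eta^{-2}$, and $\tilde\theta\geq A^{-2}$. Both terms of $F_\delta$ are multiplied by the same factor, so the rescaled functional satisfies $\tilde F_\delta(1)\leq K\tilde F_\delta(0)$. Since $\tilde\theta(0)=A^{-2}+Z_0^2$, (\ref{choice}) gives $\tilde F_\delta(0)\leq2J$. Therefore
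\begin{equation}\label{absurd}
\tilde F_\delta(1)\leq2KJ.
\end{equation}

\noindent{\it Step 3: the inviscid limit.} Integrals and norms are now taken on the large torus, and constants do not depend on $\lambda$. Let $w=\tilde v-V$ and $\tilde H=2\eps\mu\tilde\theta^\alpha|\tilde D|^2$. By Proposition \ref{balance} and the Euler equation for $V$,
\begin{align*}
\frac{d}{dt}\frac{\|w\|_2^2}2+\int\tilde H&=-\int(w\cdot\nabla V)\cdot w+2\eps\mu\int\tilde\theta^\alpha\tilde D:\nabla V\\
&\leq C\|w\|_2^2+\frac12\int\tilde H+C\eps.
\end{align*}
As $w(0)=0$, it follows that $\sup_{[0,1]}\|w\|_2^2+\int_0^1\!\int\tilde H\leq C\eps$.

Let $Y=\tilde\theta^{1/2}-A^{-1}\geq0$. For $t\leq1$, (\ref{energy}) gives
$$
\|Y(t)\|_2^2\leq\int(\tilde\theta(t)-A^{-2})\leq\|Z_0\|_2^2+C\eps.
$$
On the other hand, testing (\ref{eqy}) with $Z\geq0$, we get
$$
\frac{d}{dt}\int YZ\geq\int Yw\cdot\nabla Z+\frac{\eps\kappa}{1+2\alpha}\int\tilde\theta^{\alpha+1/2}\Delta Z\geq-C\sqrt\eps.
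$$
We have $|Y(0)-Z_0|\leq A^{-1}$ and $\|Z(1)\|_2=\|Z_0\|_2$. Expanding the square, we conclude that $\|Y(1)-Z(1)\|_2\to0$.

Consequently $\tilde\theta(1)^{(1-\delta)/2}\to Z(1)^{1-\delta}$ in $L^2$ on a fixed ball containing the support of $Z(1)$. By lower semicontinuity and (\ref{choice}),
$$
\liminf_{\lambda\to\infty}\tilde F_\delta(1)\geq4KJ,
$$
which contradicts (\ref{absurd}).\hfill$\blacksquare$

\end{document}
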